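\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\pfrac}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Stable manifolds of uniform size and instability]
{Stable manifolds of uniform size and instability for smooth difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stable manifolds of a smooth perturbation of a linear difference equation with a nonuniform dichotomy contain, at a set of times of positive density, curves of a fixed size that are contracted at a fixed rate. For perturbations of class $C^r$ it is enough that the rate of contraction, corrected by the nonuniform part, exceeds $R/r$, where $R$ bounds the growth of the linear equation. This threshold is optimal. We also prove that a Lyapunov exponent above $R/r$ implies Lyapunov instability, with no dichotomy or regularity assumption. Thus Chetaev's criterion of instability by the first approximation holds when the derivatives of all orders are bounded, and we show that it fails for every finite $r$. For a $C^\infty$ diffeomorphism of a compact manifold, a positive lower bound on the largest exponent of an ergodic measure gives a lower bound on the diameter of the unstable manifolds on a set of definite measure, while the same statement for graphs is false. This answers a question of Crovisier.
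\end{abstract}
\maketitle

\section{Introduction}

This paper asks how much of the behavior of a linear equation
$$x_{m+1}=A_mx_m,\quad m\in\N,$$
in a Banach space $X$ can be seen \emph{at a fixed distance from the origin} in the perturbed equation
$$x_{m+1}=A_mx_m+f_m(x_m),\quad m\in\N,$$
where $f_m(0)=0$ and $df_m(0)=0$. We assume that the $f_m$ are uniformly of class $C^r$, and we show that smoothness can then replace uniform hyperbolicity.

Under an exponential dichotomy in the sense of Perron~\cite{Perron}, the local stable manifolds have the same size at all times. The nonuniform theory gives less. In Pesin's theorem~\cite{Pesin,Ruelle} the size is only a measurable function of the point. For difference equations, Barreira and Valls~\cite{BV} obtained manifolds whose radii decay exponentially in time. Bento and Silva~\cite{BS} allowed arbitrary growth rates $\mu$ and $\nu$ in the uniform and nonuniform parts of the dichotomy, and obtained explicit radii that again may tend to zero. Further results for general dichotomies are in~\cite{BS2,DS}. This loss of size is the difficulty in two problems.

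The first is instability by the first approximation. Chetaev~\cite{Chetaev} stated that the zero solution is Lyapunov unstable if the linear equation is regular in the sense of Lyapunov and has a positive exponent. A gap was later found in the proof. To our knowledge, what has been established since is either a weaker kind of instability or Lyapunov instability under further hypotheses; see the survey of Leonov and Kuznetsov~\cite{LK}, and~\cite{KP,SSZ} for scalar equations. The usual methods show that solutions leave a shrinking neighborhood of the origin, while Lyapunov instability requires that they leave a fixed one.

The second is to find invariant manifolds of uniform size. Climenhaga and Pesin~\cite{ClP} obtained them with positive frequency under effective hyperbolicity, which requires the expansion to overcome both the failure of domination and the decay of angles. On surfaces there are results under strong dissipation, by Crovisier and Pujals~\cite{CrP}, for sufficiently large exponents, by Ghezal~\cite{Ghezal}, and for iterates of curves through Lebesgue typical points, by Burguet~\cite{Burguet}. As reported in~\cite{LY}, Crovisier asked whether, for a $C^\infty$ surface diffeomorphism, ergodic measures with exponents bounded away from zero have some typical points with long unstable manifolds. Luo and Yang~\cite{LY} proved this under the stronger assumption that the entropy is bounded away from zero.

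We treat both problems by one argument. Theorem~\ref{thm:stable} states that, under a nonuniform $(\mu,\nu)$-dichotomy, the stable manifolds contain uniformly contracted curves of a fixed size at a set of times of positive density. The size does not depend on the multiplicative constant of the dichotomy. Theorem~\ref{thm:instability} states that an exponent larger than $R/r$, where $R$ bounds the growth of the linear equation, implies Lyapunov instability. It needs neither regularity nor invertibility, and it proves Chetaev's assertion for equations with bounded derivatives of all orders, in particular in the classical holomorphic setting. Theorem~\ref{thm:diffeo} gives a positive answer to Crovisier's question, in every dimension, when the size of a manifold is measured by its diameter.

Examples show that these statements are optimal in several respects. The threshold $R/r$ cannot be lowered in any of the three theorems. In particular, Chetaev's assertion is false if one only assumes $\|f_m(x)\|\le c\|x\|^{1+q}$, however large $q$ is. Our manifolds are curves and may be folded, unlike the graphs in~\cite{ClP,CrP,Ghezal,LY}, and neither feature can be avoided. Indeed, Crovisier's question has a negative answer if a long manifold is required to be a Lipschitz graph through the point.

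The method has known sources. Rescaling a curve to control its highest derivative, and the resulting number $R/r$, go back to Yomdin~\cite{Yomdin}. Interpolation inequalities and the counting of times at which a curve is large are used by Burguet~\cite{Burguet}, and our density has the form of the one in the lemma of Pliss~\cite{Pliss}. In~\cite{Yomdin,Burguet,LY} a curve is cut into many pieces, whose number is compared with a volume or an entropy. The new point here is to follow a single piece, centered on the given orbit, and to let it fold. The derivative at its center then does the counting, so that the exponent of one orbit is enough.

The paper is organized as follows. Section~\ref{sec:main} contains the definitions and the three theorems, and Section~\ref{sec:examples} the examples. Theorem~\ref{thm:stable} is proved in Section~\ref{sec:proof}, and the other two theorems in Section~\ref{sec:other}.

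\section{Main Results}\label{sec:main}

Let $\N=\{0,1,2,\dots\}$. A \emph{growth rate} is a strictly increasing unbounded sequence $\mu=(\mu_n)_{n\in\N}$ with $\mu_0\ge1$. We fix a growth rate $\mu$ such that
$$\ell_n:=\log(\mu_{n+1}/\mu_n)\le1\quad\text{for every }n\in\N.$$
The \emph{lower density} of a set $\cG\subset\N$ is
$$\liminf_{N\to\infty}\frac1{\log\mu_N}\sum_{n\in\cG,\ 1\le n\le N}\ell_{n-1}.$$
The main case is $\mu_n=e^n$, where $\ell_n=1$ and this is the usual lower density.

We also fix a real number $r>1$ and write $r=k+\alpha$, with $k\ge1$ an integer and $0<\alpha\le1$. A map is of class $C^r$ if its $k$-th derivative exists and is $\alpha$-H\"older. For a map $p$ between real Banach spaces, $\|p\|_{C^r}$ is the smallest constant that bounds, on the open unit ball, the derivatives $d^jp$ for $0\le j\le k$ and the $\alpha$-H\"older constant of $d^kp$.

Let $X$ be a real Banach space and $I=[-1,1]$. A \emph{curve} is a $C^r$ map $g\colon I\to X$. We put $[g]_0=\max\|g\|$. For $s=j+\beta\le r$, with $j\in\N$ and $0<\beta\le1$, we denote by $[g]_s$ the $\beta$-H\"older constant of $g^{(j)}$. Thus $[g]_j=\max\|g^{(j)}\|$ for $1\le j\le k$. We use the norm
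$$\|g\|_r=\max\{[g]_0,[g]_1,[g]_r\}.$$
We say that $g$ has \emph{size $\rho$} if
$$g(0)=0,\qquad\max_{[-1,0]}\|g\|\ge\rho\qquad\text{and}\qquad\max_{[0,1]}\|g\|\ge\rho.$$

Given bounded linear operators $A_n$ on $X$ and maps $f_n\colon X\to X$, let $F_n=A_n+f_n$. For $m>n$ we write
$$\cA_{m,n}=A_{m-1}\cdots A_n,\qquad\cF_{m,n}=F_{m-1}\circ\dots\circ F_n,$$
and $\cA_{n,n}=\cF_{n,n}=\Id$. We assume that there are $c>0$ and $0<q\le r-1$ such that, for every $n\in\N$,
\begin{equation}\label{eq:f}
\|f_n\|_{C^r}\le c\,\ell_n\qquad\text{and}\qquad\|f_n(x)\|\le c\,\ell_n\|x\|^{1+q}\ \text{ for }\|x\|<1.
\end{equation}
If $f_n(0)=0$ and $df_n(0)=0$, the first inequality implies the second one with $q=\min\{1,r-1\}$. We call the perturbation \emph{smooth} if~\eqref{eq:f} holds for all large $r$, with $c$ depending on $r$.

Suppose that the $A_n$ are invertible and that $\nu$ is another growth rate. The linear equation admits a \emph{nonuniform $(\mu,\nu)$-dichotomy} if there are projections $P_n$ and $Q_n=\Id-P_n$, with $P_{n+1}A_n=A_nP_n$, and constants $a<0$, $b\ge a$, $\eps\ge0$ and $K\ge1$ such that, for $m\ge n$,
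\begin{equation}\label{eq:dich}
\|\cA_{m,n}P_n\|\le K\pfrac{\mu_m}{\mu_n}^a\nu_n^\eps,\qquad
\|\cA_{m,n}^{-1}Q_m\|\le K\pfrac{\mu_m}{\mu_n}^{-b}\nu_m^\eps.
\end{equation}
Since $\ell_n\le1$, the dichotomies of~\cite{BS}, where $b\ge0$, are of this kind. Allowing $b<0$ includes strong stable directions. We call
$$\cW_n=\Big\{x\in X:\ \sup_{m\ge n}\mu_m^{-a}\|\cF_{m,n}(x)\|<\infty\Big\}$$
the \emph{stable manifold} at time $n$.

\begin{theorem}\label{thm:stable}
Let the $f_n$ satisfy~\eqref{eq:f}. Assume that the linear equation admits a nonuniform $(\mu,\nu)$-dichotomy with $P_0\ne0$ and that, for some $D\ge1$ and $R>0$,
\begin{equation}\label{eq:back}
\|\cA_{m,n}^{-1}\|\le D\pfrac{\mu_m}{\mu_n}^R\quad\text{for all }m\ge n.
\end{equation}
Assume also that, for some $\lambda>R/r$,
\begin{equation}\label{eq:series}
\sum_{j=n}^\infty\ell_j\,\mu_j^{aq}\,\nu_{j+1}^\eps\le K\mu_n^{-q\lambda}\quad\text{for all }n\in\N.
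\end{equation}
Choose $\sigma$ and $\theta$ with
\begin{equation}\label{eq:sigma}
\frac Rr<\sigma<\lambda\qquad\text{and}\qquad0<\theta<\frac{\lambda-\sigma}{R-\sigma}.
\end{equation}
Then there is $\rho>0$, depending only on $r,c,D,R,\lambda,\sigma$ and $\theta$, with the following property. For every $n$ in a set of lower density at least $\theta$, the stable manifold $\cW_n$ contains an embedded curve $g$ of size $\rho$ such that
\begin{equation}\label{eq:decay}
\|\cF_{m,n}\circ g\|_r\le\frac12\pfrac{\mu_m}{\mu_n}^{-\sigma}\quad\text{for all }m\ge n.
\end{equation}
\end{theorem}

The hypotheses imply that
\begin{equation}\label{eq:order}
\lambda\le-a\le R,
\end{equation}
so~\eqref{eq:sigma} can always be satisfied. Indeed, the sum in~\eqref{eq:series} is at least $\int_{\log\mu_n}^\infty e^{aqt}\,dt=\mu_n^{aq}/|aq|$, and $0<\|P_0\|\le\|\cA_{m,0}^{-1}\|\,\|\cA_{m,0}P_0\|=O(\mu_m^{R+a})$. For smooth perturbations any $\lambda>0$ is allowed, and then any $\theta<\lambda/R$, by taking $\sigma$ small and $r$ large.

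In the second theorem there is no dichotomy and the $A_n$ need not be invertible. We denote Lebesgue measure on $\R$ by $\Leb$, and we put
$$\cB(\rho)=\{x\in X:\ \|\cF_{n,0}(x)\|\le\rho\text{ for all }n\in\N\}.$$
The zero solution is \emph{Lyapunov unstable} if, for some $\rho>0$, this set is not a neighborhood of the origin.

\begin{theorem}\label{thm:instability}
Let the $f_n$ satisfy~\eqref{eq:f} and assume that, for some $D\ge1$ and $R>0$,
\begin{equation}\label{eq:forw}
\|\cA_{m,n}\|\le D\pfrac{\mu_m}{\mu_n}^R\quad\text{for all }m\ge n.
\end{equation}
If
\begin{equation}\label{eq:exponent}
\limsup_{n\to\infty}\frac{\log\|\cA_{n,0}\|}{\log\mu_n}>\frac Rr,
\end{equation}
then the zero solution is Lyapunov unstable. More precisely, given $\sigma>R/r$ and $0<\kappa<1$, there is $\rho\in(0,1)$, depending only on $r,c,D,R,\sigma$ and $\kappa$, such that
\begin{equation}\label{eq:thin}
\liminf_{s\to0^+}\frac1{2s}\Leb\{t\in[-s,s]:\ tv\in\cB(\rho)\}\le\kappa
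\end{equation}
for every $v\in X$ with $\sup_n\mu_n^{-\sigma}\|\cA_{n,0}v\|=\infty$.
\end{theorem}

In particular, if the $A_n$ are uniformly bounded and the perturbation is smooth, with $\mu_n=e^n$, then a positive upper Lyapunov exponent implies Lyapunov instability.

Finally, let $\Phi$ be a $C^r$ diffeomorphism of a compact Riemannian manifold $M$ without boundary, and let $\Lambda$ be a compact invariant set, for instance $\Lambda=M$. Put
$$R(\Phi,\Lambda)=\lim_{n\to\infty}\frac1n\log\max_{x\in\Lambda}\|d_x\Phi^n\|.$$
Let $\iota$ be half the injectivity radius of $M$. For $\sigma,\rho>0$, let $\Lambda_{\sigma,\rho}$ be the set of points $x\in\Lambda$ for which there is an embedded curve $g\colon I\to T_xM$ of size $\rho$, with $\|g\|_r\le\iota$, such that
$$\Phi^{-m}\circ\exp_x\circ\,g\ \text{ has Lipschitz constant at most }e^{-\sigma m}\text{ for all }m\in\N.$$
The arc $\exp_x\circ\,g$ then lies in the Pesin unstable manifold of $x$, and each of its halves reaches distance $\rho$ from $x$.

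\begin{theorem}\label{thm:diffeo}
Let $R=R(\Phi,\Lambda)$, let $R/r<\lambda\le R$, and let $\sigma$ and $\theta$ satisfy~\eqref{eq:sigma}. There is $\rho>0$ such that
$$\mathfrak m(\Lambda_{\sigma,\rho})\ge\theta$$
for every ergodic probability measure $\mathfrak m$ on $\Lambda$ whose largest Lyapunov exponent is at least $\lambda$.
\end{theorem}

If $\Phi$ is $C^\infty$, this applies to every $\lambda\in(0,R]$ and every $\theta<\lambda/R$. The measure may have zero entropy or be carried by a periodic orbit, and it need not be hyperbolic. When the unstable manifold is one-dimensional, both of its branches are long. Replacing $\Phi$ by $\Phi^{-1}$ gives the statement for stable manifolds.

\section{Examples}\label{sec:examples}

We first spell out the hypotheses in the usual settings, and then show that the conclusions cannot be improved. The constructions use small oscillations near a flat tangency, a mechanism familiar from entropy theory~\cite{DN,Buzzi}. From Example~\ref{ex:chetaev} on we take $\mu_n=\nu_n=e^n$.

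\begin{example}
If $\mu_n=\nu_n=e^n$ and $aq+\eps<0$, then~\eqref{eq:series} holds with $\lambda=-a-\eps/q$, after increasing $K$. So, for uniformly bounded $A_n^{-1}$ and smooth perturbations, Theorem~\ref{thm:stable} only requires $aq+\eps<0$. For comparison, the theorem in~\cite{BS}, which concerns Lipschitz perturbations, requires $a+\eps(1+2/q)\le0$ and gives radii of order $e^{-\eps(1+2/q)n}$.

The same $\lambda$ works for $\mu_n=\nu_n=1+n$, where the classical exponents may vanish. Here $\ell_n$ is of order $1/n$, and this factor cannot be omitted from~\eqref{eq:f}. For instance, $x_{n+1}=\frac{n+2}{n+1}x_n-x_n^3$ satisfies~\eqref{eq:forw} and~\eqref{eq:exponent} with $R=1$, but each small interval $[-\delta,\delta]$ is invariant for large $n$.

Theorem~\ref{thm:instability} applies, after a rescaling of $x$, to the time-one maps of $x'=A(t)x+f(t,x)$ when $A$ is bounded, $f$ and $d_xf$ vanish at $x=0$, and each $x$-derivative of $f$ is bounded on a fixed ball, uniformly in $t$. By Cauchy's estimates this includes real equations with $f$ holomorphic and bounded on a fixed complex ball. In exponential charts it also applies to every orbit of a $C^\infty$ map of a compact manifold. Hence such a map has sensitive dependence on initial conditions at \emph{every} point whose upper exponent exceeds $\sigma>0$, with a sensitivity constant that depends only on the map and on $\sigma$.
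\end{example}

\begin{example}\label{ex:chetaev}
Given $r>1$ and $R>0$, we construct a planar equation satisfying~\eqref{eq:forw}, and~\eqref{eq:f} with $q=r-1$, whose linear part is regular with largest exponent $\lambda=R/r$ and whose zero solution is globally asymptotically stable.

Take $\varphi\in C^\infty(\R)$ with compact support, $|\varphi|\le1$ and $\varphi(z)=z$ near $0$. For $i\ge1$ put
$$\psi_i(x)=i^{-1}e^{-Ri}\varphi(e^{\lambda i}x),\qquad H_i(x,y)=(y+\psi_i(x),x),\qquad L=\diag(e^R,e^{-2R}).$$
Let $(F_n)$ be the sequence $H_1,L,H_2,L,L,H_3,\dots$, where $H_i$ is followed by $i$ copies of $L$, and let $A_n=dF_n(0)$. Since $r\lambda=R$ and $|\varphi(z)-z|\le C|z|^r$, condition~\eqref{eq:f} holds with $q=r-1$. Since $\|dH_i(0)\|\le1+\psi_i'(0)$ and $\sum\psi_i'(0)<\infty$, condition~\eqref{eq:forw} holds too.

Let $(x_i,y_i)$ be the state just before $H_i$ is applied. Then $y_{i+1}=e^{-2Ri}x_i$ and
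$$x_{i+1}=i^{-1}\varphi(e^{\lambda i}x_i)+e^{-R(i-2)}x_{i-1},\quad i\ge2.$$
Therefore $x_i\to0$, uniformly for bounded initial data. The coordinates of the states between $H_i$ and $H_{i+1}$ are bounded by $\max\{|x_i|,|x_{i+1}|\}$. Together with continuity over finite times, this gives global asymptotic stability.

For the linear equation the recurrence is $x_{i+1}=p_ix_i+e^{-R(i-2)}x_{i-1}$, with $p_i=i^{-1}e^{\lambda i}$. The solution starting at $(1,1)$ is positive, so $x_{i+1}/x_i\ge p_i$, and then $x_{i+1}/x_i=p_i+o(1)$. Thus $\log x_i=\lambda i^2/2+o(i^2)$, while $H_i$ is applied at time $i^2/2+O(i)$. The matrices $A_n$ have nonnegative entries, and $A_n^{\pm1}$ are uniformly bounded. Hence
$$\frac1n\log\|\cA_{n,0}\|\to\lambda\qquad\text{and}\qquad\frac1n\log|\det\cA_{n,0}|\to-R.$$
The existence of these two limits implies that the linear equation is regular, with exponents $\lambda$ and $-R-\lambda$ (see~\cite[Section 1]{Ruelle}). So equality cannot be allowed in~\eqref{eq:exponent}.

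The example also exists in continuous time. With $J=\diag(1,-1)$, replace $H_i$ by $J^iH_iJ^{i-1}$. This is an isometric change of variables, and the new map is a rotation by $\pm\pi/2$ followed by the shear $(x,y)\mapsto(x+\psi_i(\pm y),y)$. The rotation, the shear and $L$ are time-one maps of vector fields. Running these fields one after another, with smooth cutoffs in time, gives an asymptotically stable equation $x'=A(t)x+f(t,x)$ with $\|f(t,x)\|\le C\|x\|^r$, whose linear part is bounded, regular and has a positive exponent.
\end{example}

\begin{example}
With the maps of Example~\ref{ex:chetaev}, consider $x_{n+1}=F_n^{-1}(x_n)$. We have $H_i^{-1}(x,y)=(y,x-\psi_i(y))$, so~\eqref{eq:f} still holds. The $A_n$ are symmetric, so the new linear evolution is $(\cA_{m,n}^{\mathsf T})^{-1}$. It satisfies~\eqref{eq:back} and is regular, with exponents $-R/r$ and $R+R/r$. By regularity~\cite{BP}, for every small $\eps>0$ it admits a dichotomy with $a=-R/r+\eps$ and $b=0$. Thus~\eqref{eq:series} can be satisfied with any positive $\lambda<R/r$.

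Let $\xi_i$ be the first coordinate of a solution just after $H_i^{-1}$ is applied. Then
$$\xi_i=e^{-R(i+2)}\xi_{i+2}+e^{Ri}\psi_{i+1}(\xi_{i+1}),\qquad\text{so}\qquad|\xi_i|\le e^{-R}|\xi_{i+2}|+1/i.$$
For a bounded solution this gives $|\xi_i|\le(1-e^{-R})^{-1}/i$. The coordinates of the states between $H_i^{-1}$ and $H_{i+1}^{-1}$ are bounded by $\max\{|\xi_i|,|\xi_{i+1}|\}$. Hence the whole of $\cW_n$ has diameter $O(n^{-1/2})$, and the threshold $R/r$ in Theorem~\ref{thm:stable} cannot be lowered.
\end{example}

\begin{example}
The curves in Theorem~\ref{thm:stable} cannot be replaced by discs of the dimension of the stable space. For $i=1,2,\dots$, apply $H(x,y)=(y,x+y^2)$ and then $i$ copies of $\diag(e^{-2},e)$. The linear part permutes the axes, and $\log\|\cA_{n,0}v\|=-n/2+O(\sqrt n)$ for both coordinate vectors $v$. So there is a dichotomy with $P_n=\Id$ and $a=-1/2+\eps$ for every small $\eps>0$, and the perturbation is smooth.

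Suppose that the solution through $(x,y)$ at time $n$ stays in the unit ball, and that the next maps are $j$ diagonal ones, then $H$, then a block of $i$ diagonal ones. Then $|y^2+e^{-4j}x|\le e^{-i}$. These points form a set of area $O(e^{-i/2})$, which tends to zero as $n\to\infty$.
\end{example}

\begin{example}\label{ex:sphere}
We now give two diffeomorphisms of the sphere. Let $\Phi_0$ be a $C^\infty$ diffeomorphism of $\R^2$, equal to the identity outside a compact set, such that
\begin{align*}
\Phi_0(x,y)&=(e^{12}x,e^{-24}y)&&\text{for }|x|\le2e^{-12},\ |y|\le2,\\
\Phi_0(1+u,y)&=(y,1-u)&&\text{for }|u|,|y|\le1/4.
\end{align*}
It exists because both formulas preserve orientation, the two rectangles are disjoint, and so are their images. Let $\zeta\in C^\infty(\R)$ be equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Given functions $\chi_n$ with $\chi_n(0)=0$ and a large $n_0$, put
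$$\psi(u)=\sum_{n\ge n_0}\zeta\big(n^3(u-\tfrac1n)\big)\,e^{-12n}\Big(1+\tfrac1n-e^{-12n}(1-\tfrac1n)+\chi_n(u-\tfrac1n)\Big).$$
The terms have disjoint supports. Let $\Phi$ be $\Phi_0$ followed by the map $(x,y)\mapsto(x+\zeta(x)\psi(1-y),y)$. In both cases below $\psi$ is small, so $\Phi$ is a diffeomorphism, and it extends to the sphere. For $0\le j\le n$ and $|s|,|t|\le n^{-3}$ define
$$\pi_j(s,t)=\Big(e^{12(j-n)}(1+\tfrac1n+s),\ e^{-24j}(1-\tfrac1n-t)\Big).$$
Substitution gives $\Phi\circ\pi_j=\pi_{j+1}$ for $j<n$ and $\Phi\circ\pi_n=\pi_0\circ T_n$, where
$$T_n(s,t)=(\chi_n(s)-e^{-12n}t,\ s).$$
So the points $\pi_j(0,0)$ form an orbit $O_n$ of period $n+1$. The closure $\Lambda$ of $\bigcup O_n$ contains the origin, and $\|d\Phi\|\le e^{12}$ on it. Hence $R(\Phi,\Lambda)=12$.

\smallskip
(a) \emph{The threshold in Theorem~\ref{thm:diffeo} cannot be lowered.} Take $\chi_n(s)=e^{-\sqrt n}\sin(e^{12n/r}s)$. The $C^r$ norm of the $n$-th term of $\psi$ is at most $e^{-\sqrt n}$ times a fixed power of $n$, so $\Phi$ is $C^r$. The positive exponent of $O_n$ tends to $12/r$. But $T_n$ maps the square $|s|,|t|\le2e^{-\sqrt n}$ into itself. So the whole unstable manifold of each point of $O_n$ has diameter $O(e^{-\sqrt n})$.

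\smallskip
(b) \emph{The curves in Theorem~\ref{thm:diffeo} cannot be taken to be graphs.} Take $\chi_n(s)=e^ns-e^{11n}s^3$. The $C^j$ norm of the $n$-th term of $\psi$ is $O(n^{3j}e^{-n})$, so $\Phi$ is $C^\infty$. The exponents of $O_n$ tend to $1$ and $-13$. In the coordinates $(z,w)=e^{5n}(s,t)$, the polynomial map $T_n$ becomes
$$(z,w)\mapsto(e^nz(1-z^2)-e^{-12n}w,\ z).$$
Let $\beta>1$ be its expanding eigenvalue at the origin. The linearizing parametrization of its unstable manifold has the form $\tau\mapsto(z(\tau),z(\tau/\beta))$, with $z(0)=0$, $z'(0)\ne0$ and
$$z(\beta\tau)=e^nz(\tau)\big(1-z(\tau)^2\big)-e^{-12n}z(\tau/\beta).$$
Let $Z=\sup_{\tau>0}|z(\tau)|$. If $Z\le1$, a parameter with $|z(\tau)|=Z/2$ would give $Z\ge\frac38e^nZ-e^{-12n}Z$, which is false. So there is a first $\tau_0>0$ with $|z(\tau_0)|=1$. The recurrence gives
$$|z(\beta\tau_0)|\le e^{-12n},\qquad|z(\beta^2\tau_0)|\le2e^{-11n}.$$
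It also gives $|z|\le e^n$ on $[0,\beta\tau_0]$ and $|z|\le2e^{4n}$ on $[0,\beta^2\tau_0]$.

Let $\Gamma$ be the arc $0\le\tau\le\beta^2\tau_0$. On it we have $|s|,|t|\le2e^{-n}\le n^{-3}$, so $\pi_j(\Gamma)$ is an initial arc of an unstable branch of $\pi_j(0,0)$, of diameter $O(e^{-n})$. Both $|z|$ and $|w|$ take the value $1$ on $\Gamma$, and both are at most $2e^{-11n}$ at its endpoints. Since $\pi_j$ rescales each coordinate separately, the distance between the endpoints of $\pi_j(\Gamma)$ is at most $4e^{-11n}$ times its diameter. The same holds for the other branch, because $T_n$ is odd.

On a Lipschitz graph with a given constant, the diameter of a subarc is at most a fixed multiple of the distance between its endpoints. Therefore any arc of unstable manifold that passes through a point of $O_n$ and is such a graph has diameter $O(e^{-n})$, although the exponents of $O_n$ are bounded away from zero.
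\end{example}

\section{Proof of Theorem~\ref{thm:stable}}\label{sec:proof}

We use the classical interpolation inequality
\begin{equation}\label{eq:interp}
[g]_s\le C\,[g]_0^{1-s/r}\,\|g\|_r^{s/r},\qquad0\le s\le r,
\end{equation}
where $C$ depends only on $r$ and $s$; see~\cite[Appendix A]{Hormander}. It extends from scalar functions to curves in $X$ by composing with linear functionals of norm one. For $0<\tau\le1$ we have $[g(\tau\,\cdot)]_s\le\tau^s[g]_s$, and hence
\begin{equation}\label{eq:scale}
\|g(\tau\,\cdot)\|_r\le\tau\|g\|_r\quad\text{if }g(0)=0.
\end{equation}

The first lemma is a version of the standard tame estimate for compositions.

\begin{lemma}\label{lem:tame}
There is $C_r\ge1$, depending only on $r$, with the following property. Let $0<q\le r-1$, and let $p$ satisfy $\|p\|_{C^r}\le c$ and $\|p(x)\|\le c\|x\|^{1+q}$ for $\|x\|<1$. Then $\|dp(x)\|\le c\|x\|^q$ for $\|x\|<1$, and
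$$\|p\circ g\|_r\le C_r\,c\,[g]_0^q\,\|g\|_r$$
for every curve $g$ with $[g]_0<1$.
\end{lemma}

\begin{proof}
Let $l$ be the largest integer smaller than $1+q$, so that $1\le l\le k$. By Taylor's formula, $d^jp(0)=0$ for $j\le l$. The map $d^lp$ is Lipschitz with constant $c$ if $l<k$, and $\alpha$-H\"older with constant $c$ if $l=k$. In both cases $\|d^lp(x)\|\le c\|x\|^{1+q-l}$. Integrating along rays when $j<l$, we obtain
\begin{equation}\label{eq:dp}
\|d^jp(x)\|\le c\|x\|^{\max\{1+q-j,\,0\}},\qquad0\le j\le k.
\end{equation}
This gives the bound on $dp$, and the bounds on $[p\circ g]_0$ and $[p\circ g]_1$.

The derivative $(p\circ g)^{(k)}$ is a sum, with a number of terms depending only on $k$, of expressions
$$d^jp(g)\big(g^{(i_1)},\dots,g^{(i_j)}\big),\qquad i_1+\dots+i_j=k,\quad i_1,\dots,i_j\ge1.$$
We bound the $\alpha$-H\"older constant of such an expression by varying one factor at a time. Write $\eta=[g]_0$. By~\eqref{eq:interp}, a product of $m$ seminorms of $g$ whose indices add up to $r$ is at most $C\eta^{m-1}\|g\|_r$.

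Varying a factor $g^{(i)}$ contributes at most $Cc\,\eta^{\max\{1+q-j,0\}}\eta^{j-1}\|g\|_r$. If $j<k$, the $\alpha$-H\"older constant of $d^jp\circ g$ is at most $c\,\eta^{\max\{q-j,0\}}[g]_\alpha$ by~\eqref{eq:dp}, so varying this factor contributes at most $Cc\,\eta^{\max\{q-j,0\}}\eta^j\|g\|_r$. If $j=k$, it contributes at most $c[g]_1^{\alpha+k}\le Cc\,\eta^{r-1}\|g\|_r$. In each case the exponent of $\eta$ is at least $q$.
\end{proof}

Next we show that a curve whose highest seminorm is relatively small cannot spend much time near the origin.

\begin{lemma}\label{lem:remez}
For every $\kappa\in(0,1)$ there is $\gamma\in(0,1)$, depending only on $r$ and $\kappa$, such that every nonconstant curve with $[g]_r\le\gamma[g]_1$ satisfies
$$\Leb\{t\in I:\ \|g(t)\|\le\gamma[g]_1\}\le\kappa.$$
\end{lemma}

\begin{proof}
We may assume that $[g]_1=1$. Choose $t_0\in I$ and a functional $x^*$ of norm one with $x^*(g'(t_0))=1$. Let $P$ be the Taylor polynomial of degree $k$ of $x^*\circ g$ at $t_0$. Then $P'(t_0)=1$ and $|x^*\circ g-P|\le2^r\gamma$ on $I$. Hence $|P|\le(1+2^r)\gamma$ on the set $E=\{t\in I:\|g(t)\|\le\gamma\}$. The inequalities of Markov and Remez~\cite[Section 5.1]{BE} give
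$$\max_I|P'|\le k^2\max_I|P|\qquad\text{and}\qquad\max_I|P|\le\pfrac{8}{\Leb E}^k\max_E|P|.$$
If $\Leb E>\kappa$, it follows that $1\le k^2(8/\kappa)^k(1+2^r)\gamma$. This is false for small $\gamma$.
\end{proof}

The following lemma is the main step in all three theorems.

\begin{lemma}\label{lem:main}
Let $c>0$, $0<R<R'$, $R'/r\le\sigma<R'$ and $0<\kappa<1$. There is $\rho_0\in(0,1/2]$, depending only on these numbers and on $r$, with the following property.

Let $N\le\infty$. For $0\le j<N$, let $w_j\in(0,1]$ and let $T_j=L_j+p_j$ map the open unit ball of a Banach space $X_j$ to a Banach space $X_{j+1}$, where $L_j$ is linear and
$$\|L_j\|\le e^{Rw_j},\qquad\|p_j\|_{C^r}\le cw_j,\qquad p_j(0)=0,\qquad dp_j(0)=0.$$
Let $g_0$ be a curve in $X_0$ with $g_0(0)=0$ and $\|g_0\|_r\le\rho_0$. Then there are numbers $0<\tau_j\le e^{-\sigma w_j}$ and a set $G$ of indices $j<N$ such that the curves
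$$g_{j+1}(t)=T_j\big(g_j(\tau_jt)\big)$$
are well defined and the following hold:
\begin{enumerate}[$1)$]
\item $\|g_j\|_r\le1/2$ for every $j$;
\item $\Leb\{t\in I:\|g_j(t)\|\le\rho_0\}\le\kappa$ for every $j\in G$;
\item for every finite $n\le N$,
$$(R'-\sigma)\sum_{j\in G,\ j<n}w_j\ \ge\ \log\|L_{n-1}\cdots L_0\,g_0'(0)\|-\sigma\sum_{j<n}w_j.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:tame} applies to $p_j$ with the exponent $q_0=\min\{1,r-1\}$ and the constant $cw_j$. Take $\gamma$ from Lemma~\ref{lem:remez}. Choose $\delta\in(0,1/2]$ so small that
$$C_r\,c\,\delta^{q_0}\le(R'-R)\gamma e^{-R'},\qquad\text{and put}\qquad\rho_0=\gamma e^{-R'}\delta.$$
Call a curve $g$ \emph{admissible} if
$$g(0)=0,\qquad[g]_1\le\delta,\qquad[g]_r\le\rho_0.$$
The curve $g_0$ is admissible, and every admissible curve has $\|g\|_r\le\delta$. If $g$ is an admissible curve in $X_j$, Lemma~\ref{lem:tame} gives
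$$[p_j\circ g]_1\le(R'-R)w_j[g]_1\qquad\text{and}\qquad[p_j\circ g]_r\le C_rcw_j\delta^{1+q_0}\le(R'-R)w_j\rho_0.$$
Since $e^{Rw}+(R'-R)w\le e^{R'w}$ for $w\ge0$, we get
\begin{equation}\label{eq:step}
[T_j\circ g]_1\le e^{R'w_j}[g]_1\qquad\text{and}\qquad[T_j\circ g]_r\le e^{R'w_j}\rho_0.
\end{equation}

Suppose that $g_j$ has been defined and is admissible. If $[g_j]_1\ge e^{-R'}\delta$, we put $j$ in $G$ and take $\tau_j=e^{-R'w_j}$. Otherwise we take $\tau_j=e^{-\sigma w_j}$. In both cases $\tau_j^r\le e^{-r\sigma w_j}\le e^{-R'w_j}$, so~\eqref{eq:step} gives $[g_{j+1}]_r\le\rho_0$. It also gives
$$[g_{j+1}]_1\le\tau_je^{R'w_j}[g_j]_1.$$
For $j\in G$ the right side equals $[g_j]_1\le\delta$, and for $j\notin G$ it is at most $e^{R'}[g_j]_1<\delta$. So $g_{j+1}$ is admissible, and 1) follows by induction.

For $j\in G$ we have $[g_j]_r\le\rho_0\le\gamma[g_j]_1$, and 2) follows from Lemma~\ref{lem:remez}. Finally, by the chain rule,
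$$\tau_0\cdots\tau_{n-1}\,\|L_{n-1}\cdots L_0\,g_0'(0)\|=\|g_n'(0)\|\le1.$$
Taking logarithms gives 3).
\end{proof}

The dichotomy is used only to produce a small curve in the stable manifold at a late time. We obtain it by the Lyapunov--Perron method in a space of curves.

\begin{lemma}\label{lem:seed}
Under the hypotheses of Theorem~\ref{thm:stable}, there is $\xi\in P_0(X)\setminus\{0\}$ such that the following holds for all sufficiently small $\omega_0>0$. For every $N\in\N$ there is an embedded curve $u$ in $\cW_N$ with
$$u(0)=0,\qquad u'(0)=\omega_0\mu_N^\lambda\cA_{N,0}\xi,\qquad\|\cF_{m,N}\circ u\|_r\le2\omega_0\pfrac{\mu_m}{\mu_N}^a\ \text{ for }m\ge N.$$
\end{lemma}

\begin{proof}
By~\eqref{eq:dich} we can choose a nonzero $\xi\in P_0(X)$ with $\|\cA_{m,0}\xi\|\le\mu_m^a$ for all $m$. Let $\omega_0<1/2$ be so small that
$$\vartheta:=C_r\,c\,K^2e^{-a}(2\omega_0)^q\le1/2,$$
and put $\omega=\omega_0\mu_N^\lambda$. By~\eqref{eq:order},
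\begin{equation}\label{eq:omega}
2\omega\mu_m^a\le2\omega_0(\mu_m/\mu_N)^a<1\quad\text{for }m\ge N.
\end{equation}
Let $\mathcal Y$ be the set of sequences $(u_m)_{m\ge N}$ of curves with $u_m(0)=0$ and $\|u_m\|_r\le2\omega\mu_m^a$, with the distance $\sup_m\mu_m^{-a}[u_m-\bar u_m]_0$. This space is complete. Indeed, by~\eqref{eq:interp}, a uniformly Cauchy sequence of curves that is bounded in $\|\cdot\|_r$ converges in $C^k$, and the bound passes to the limit.

Put
$$\mathcal K_{m,j}=\begin{cases}\cA_{m,j+1}P_{j+1}&\text{if }j<m,\\-\cA_{j+1,m}^{-1}Q_{j+1}&\text{if }j\ge m.\end{cases}$$
Using~\eqref{eq:dich}, $b\ge a$ and $\ell_j\le1$, we have in both cases
$$\|\mathcal K_{m,j}\|\le K\pfrac{\mu_m}{\mu_{j+1}}^a\nu_{j+1}^\eps\le Ke^{-a}\pfrac{\mu_m}{\mu_j}^a\nu_{j+1}^\eps.$$
Define an operator $\mathcal J$ on $\mathcal Y$ by
$$(\mathcal Ju)_m(t)=\omega t\,\cA_{m,0}\xi+\sum_{j=N}^\infty\mathcal K_{m,j}f_j(u_j(t)).$$
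By Lemma~\ref{lem:tame} and~\eqref{eq:series},
$$\sum_{j=N}^\infty\|\mathcal K_{m,j}\|\,\|f_j\circ u_j\|_r
\le C_rcKe^{-a}(2\omega)^{1+q}\mu_m^a\sum_{j=N}^\infty\ell_j\mu_j^{aq}\nu_{j+1}^\eps\le2\vartheta\omega\mu_m^a.$$
So the series converges in $\|\cdot\|_r$ and $\mathcal J(\mathcal Y)\subset\mathcal Y$. On the ball of radius $2\omega\mu_j^a$, the Lipschitz constant of $f_j$ is at most $c\ell_j(2\omega\mu_j^a)^q$. The same computation then shows that $\mathcal J$ has Lipschitz constant at most $\vartheta$.

Let $(u_m)$ be the fixed point. Since $\mathcal K_{m+1,j}-A_m\mathcal K_{m,j}$ equals $\Id$ for $j=m$ and vanishes otherwise, we have $u_{m+1}=F_m\circ u_m$. By~\eqref{eq:omega}, the curve $u=u_N$ satisfies the required bound and lies in $\cW_N$. The formula for $u'(0)$ follows from $df_j(0)=0$. Finally, $P_Nu(t)=\omega t\cA_{N,0}\xi$, so $u$ is embedded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
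We will apply Lemma~\ref{lem:main} backwards in time. We have $\|A_n^{-1}\|\le De^R$ and $F_n=A_n\circ(\Id+A_n^{-1}f_n)$. By the inverse function theorem there is $\varrho\in(0,1]$ such that $F_n$ has a local inverse $S_n$ on the ball of radius $\varrho$, with $S_n(0)=0$ and values in the open unit ball. The number $\varrho$ and the $C^r$ bounds of $S_n$ depend only on $r,c,D$ and $R$. The identity
$$S_n=A_n^{-1}-A_n^{-1}f_n\circ S_n$$
shows that the nonlinear part of $S_n$ has $C^r$ norm at most a constant times $\ell_n$ on that ball.

Define equivalent norms on $X$ by
$$|v|_n=\varrho^{-1}\max_{0\le j\le n}(\mu_n/\mu_j)^{-R}\|\cA_{n,j}^{-1}v\|.$$
By~\eqref{eq:back},
$$\varrho^{-1}\|v\|\le|v|_n\le D\varrho^{-1}\|v\|\qquad\text{and}\qquad|A_n^{-1}v|_n\le e^{R\ell_n}|v|_{n+1}.$$
So $S_n$ is defined on the open unit ball of $|\cdot|_{n+1}$. As a map into $(X,|\cdot|_n)$, its nonlinear part has $C^r$ norm at most $c'\ell_n$, where $c'$ depends only on $r,c,D$ and $R$.

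By~\eqref{eq:sigma} we can choose $R'$ with
$$R<R'\le r\sigma\qquad\text{and}\qquad\frac{\lambda-\sigma}{R'-\sigma}\ge\theta.$$
Let $\rho_0$ be given by Lemma~\ref{lem:main} for $c',R,R',\sigma$ and $\kappa=1/2$, and put $\rho=\varrho\rho_0/D$. This number depends only on the quantities listed in the theorem. Let $\cG$ be the set of times $n$ at which $\cW_n$ contains an embedded curve of size $\rho$ satisfying~\eqref{eq:decay}.

Fix $\omega_0\le\rho/2$ as in Lemma~\ref{lem:seed}. Given $N\ge1$, let $u$ be the curve provided by that lemma. Its $C^r$ norm with respect to $|\cdot|_N$ is at most $2\omega_0D/\varrho\le\rho_0$. So Lemma~\ref{lem:main} applies with
$$X_j=(X,|\cdot|_{N-j}),\qquad T_j=S_{N-1-j},\qquad w_j=\ell_{N-1-j},\qquad g_0=u.$$
Write $h_n=g_{N-n}$ for $0\le n\le N$. These curves are embedded, because $u$ is embedded and each $S_n$ is a diffeomorphism onto its image. By construction, for $n\le m\le N$,
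$$\cF_{m,n}(h_n(t))=h_m(\tau_{m,n}t)\qquad\text{with}\qquad0<\tau_{m,n}\le(\mu_m/\mu_n)^{-\sigma}.$$
By~\eqref{eq:scale} and property 1), the curve $h_n$ satisfies~\eqref{eq:decay} for $n\le m\le N$. For $m>N$ we have $\cF_{m,n}(h_n(t))=\cF_{m,N}(u(\tau_{N,n}t))$, and so
$$\|\cF_{m,n}\circ h_n\|_r\le2\omega_0\pfrac{\mu_m}{\mu_N}^a\pfrac{\mu_N}{\mu_n}^{-\sigma}\le\frac12\pfrac{\mu_m}{\mu_n}^{-\sigma},$$
because $a<-\sigma$. The first of these inequalities also shows that $h_n$ lies in $\cW_n$.

If $N-n\in G$, property 2) shows that $|h_n(t)|_n>\rho_0$, and hence $\|h_n(t)\|>\rho$, outside a subset of $I$ of measure at most $1/2$. So $h_n$ has size $\rho$ and $n\in\cG$. Since $\cA_{N,0}^{-1}u'(0)=\omega_0\mu_N^\lambda\xi$, property 3) gives
$$(R'-\sigma)\sum_{n\in\cG,\ 1\le n\le N}\ell_{n-1}\ \ge\ (\lambda-\sigma)\log\mu_N+\log(\omega_0\|\xi\|).$$
Here $\cG$, $\omega_0$ and $\xi$ do not depend on $N$. Dividing by $\log\mu_N$ and letting $N\to\infty$, we conclude that $\cG$ has lower density at least $\theta$.
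\end{proof}

\section{Proofs of Theorems~\ref{thm:instability} and~\ref{thm:diffeo}}\label{sec:other}

For instability we apply Lemma~\ref{lem:main} forwards in time, starting from a straight segment.

\begin{proof}[Proof of Theorem~\ref{thm:instability}]
We first prove~\eqref{eq:thin}. If $\sigma\ge R$, no vector $v$ satisfies its hypothesis, so we may assume that $\sigma<R$. Define
$$|v|_n=\sup_{m\ge n}(\mu_m/\mu_n)^{-R}\|\cA_{m,n}v\|.$$
By~\eqref{eq:forw}, $\|v\|\le|v|_n\le D\|v\|$ and $|A_nv|_{n+1}\le e^{R\ell_n}|v|_n$. In these norms $\|f_n\|_{C^r}\le Dc\,\ell_n$. Let $\rho_0$ be given by Lemma~\ref{lem:main} for $Dc$, $R$, $R'=r\sigma$, $\sigma$ and $\kappa$, and put $\rho=\rho_0/D$.

Let $v$ be such that $\mu_n^{-\sigma}\|\cA_{n,0}v\|$ is unbounded. Rescaling $v$ does not affect~\eqref{eq:thin}, so we may assume that $|v|_0=\rho_0$. We apply the lemma with $N=\infty$, $X_j=(X,|\cdot|_j)$, $T_j=F_j$, $w_j=\ell_j$ and $g_0(t)=tv$. Then
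$$g_n(t)=\cF_{n,0}(s_ntv),\qquad\text{where}\quad s_n=\tau_0\cdots\tau_{n-1}\le(\mu_n/\mu_0)^{-\sigma}\to0.$$
The right side of the inequality in property 3) is unbounded from above, so $G$ is infinite. If $s_ntv\in\cB(\rho)$, then $|g_n(t)|_n\le\rho_0$. By property 2),
$$\Leb\{t\in[-s_n,s_n]:\ tv\in\cB(\rho)\}\le\kappa s_n\quad\text{for every }n\in G,$$
and~\eqref{eq:thin} follows.

Now assume~\eqref{eq:exponent}, and take $\sigma$ strictly between its two sides. Then $\mu_n^{-\sigma}\|\cA_{n,0}\|$ is unbounded. By the uniform boundedness principle, so is $\mu_n^{-\sigma}\|\cA_{n,0}v\|$ for some $v$. By~\eqref{eq:thin}, the set $\cB(\rho)$ is not a neighborhood of the origin.
\end{proof}

The last proof uses the fact that the size in Theorem~\ref{thm:stable} does not depend on $K$.

\begin{proof}[Proof of Theorem~\ref{thm:diffeo}]
If we add the condition $\|g(t)-g(t')\|\ge|t-t'|/i$ to the definition of $\Lambda_{\sigma,\rho}$, we obtain a compact set, by the Arzel\`a--Ascoli theorem. The union of these sets over $i\ge1$ is $\Lambda_{\sigma,\rho}$, which is therefore a Borel set.

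Choose $R_1>R$ and $\lambda_1<\lambda$ such that~\eqref{eq:sigma} still holds with $R_1$ and $\lambda_1$ in place of $R$ and $\lambda$. Choose $0<\varrho\le\min\{\iota,1\}$ so small that, for every $x\in M$, the map $\exp_x$ is $2$-Lipschitz on the ball of radius $\varrho$, and $\Phi^{-1}$ sends the image of this ball to within distance $\iota$ of $\Phi^{-1}(x)$.

Given $x\in\Lambda$, put $x_n=\Phi^{-n}(x)$ and identify each $T_{x_n}M$ isometrically with $\R^{\dim M}$. On the open unit ball define
$$F_n(v)=\varrho^{-1}\exp_{x_{n+1}}^{-1}\big(\Phi^{-1}(\exp_{x_n}(\varrho v))\big),$$
and extend $F_n$ arbitrarily outside it. Let $A_n=dF_n(0)$ and $\mu_n=\nu_n=e^n$. Then~\eqref{eq:f} holds with $q=\min\{1,r-1\}$. Since $\cA_{m,n}^{-1}=d_{x_m}\Phi^{m-n}$, condition~\eqref{eq:back} holds with $R_1$. The constants $c$ and $D$ do not depend on $x$. Let $\rho_1$ be the size given by Theorem~\ref{thm:stable} for $r,c,D,R_1,\lambda_1,\sigma$ and $\theta$, and put $\rho=\varrho\rho_1$.

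Let $\mathfrak m$ be an ergodic measure on $\Lambda$ with largest exponent $\lambda^+\ge\lambda$. For $\mathfrak m$-almost every $x$, let $P_n$ be the projection onto the Oseledets space of $\lambda^+$ at $x_n$, along the sum of the other Oseledets spaces. By the standard tempered estimates for the Oseledets splitting~\cite{BP}, for every sufficiently small $\eps>0$ there is a finite $K=K(x,\eps)$ such that~\eqref{eq:dich} holds with $a=b=-\lambda^++\eps$. Take $\eps$ so small that $-a-\eps/q\ge\lambda_1$. Then~\eqref{eq:series} holds with $\lambda_1$, after increasing $K$.

By Theorem~\ref{thm:stable}, for all $n$ in a set of lower density at least $\theta$ there is an embedded curve $g$ of size $\rho_1$ satisfying~\eqref{eq:decay}. Its iterates stay in the open unit ball, so for every $m\in\N$
$$\Phi^{-m}\circ\exp_{x_n}\circ\,(\varrho g)=\exp_{x_{n+m}}\circ\,(\varrho\,\cF_{n+m,n}\circ g).$$
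The right side has Lipschitz constant at most $e^{-\sigma m}$. The curve $\varrho g$ has size $\rho$ and $\|\varrho g\|_r\le\iota$, so $x_n\in\Lambda_{\sigma,\rho}$. Birkhoff's ergodic theorem, applied to $\Phi^{-1}$, now gives $\mathfrak m(\Lambda_{\sigma,\rho})\ge\theta$.
\end{proof}

\end{document}
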